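\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,latexsym,amssymb}
\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lemma}[prop]{Lemma}
\newcommand{\proof}[1][]{{\it Proof#1: }}
\newcommand{\qed}{\hspace*{\fill} $\Box$ \vspace{3mm}}
\newcommand{\ZZ}{{\mathbb Z}}
\newcommand{\CC}{{\mathbb C}}
\newcommand{\DD}{{\mathbb D}}
\newcommand{\PP}{{\mathbf P}}
\newcommand{\U}{{\cal U}}
\newcommand{\Y}{{\cal Y}}
\newcommand{\OO}{{\cal O}}
\newcommand{\BB}{{\cal B}}
\newcommand{\Br}{\operatorname{Br}}
\newcommand{\s}{\sigma}
\newcommand{\e}{\varepsilon}
\newcommand{\z}{\zeta}
\renewcommand{\labelenumi}{\roman{enumi})}

\begin{document}

{\noindent \Large \bf Fundamental groups of discriminant complements\\[3mm]
by degree doubling\\[6mm]}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
Let $X$ be any complex projective manifold and $L$ a sufficiently ample line
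bundle. We give a presentation for the fundamental group of the space of
smooth divisors in $|2L|$. It is built from the corresponding group of a
member of $|L|$, with one new generator for each singular fibre of a Lefschetz
pencil in $|L|$.

For surfaces the result is purely topological: the group is written down in
terms of a surface braid group and the vanishing cycles of the pencil. This
solves the problem of Dolgachev and Libgober for every projective surface and
every sufficiently ample class divisible by two.
\end{abstract}

\section{Introduction}

Let $X$ be a connected complex projective manifold of dimension $n\geq1$, and
let $V$ be a vector space of sections of a line bundle which embeds $X$. For a
closed submanifold $Y\subset X$ we put
$$
\U(Y)=\{\,c\in V\mid c|_Y\text{ vanishes transversally}\,\},\qquad
G(Y)=\pi_1\U(Y).
$$
The image $\PP\U(X)$ of $\U(X)$ in $\PP V$ is the complement of the
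discriminant. Dolgachev and Libgober \cite{dl} asked for its fundamental
group. On $\PP^1$ it is Zariski's spherical braid group \cite{z}, and on the
other curves there is an equally general answer.

\begin{thm}[Dolgachev, Libgober \cite{dl} and Shimada \cite{sh}]
\label{curves}
Let $V$ be a complete linear system of degree $d\geq2g+5$ on a curve $F$ of
genus $g\geq1$. Then $\pi_1\PP\U(F)$ maps isomorphically onto the kernel of
the natural map from the braid group $\Br_d(F)$ to $H_1(F,\ZZ)$.
\end{thm}

In higher dimension the presentations known to us concern special rational
varieties. L\"onne treated projective spaces \cite{pdisc} and the triple
sections of ruled manifolds which underlie Weierstrass fibrations \cite{wei},
in both cases starting from his work on Brieskorn--Pham singularities
\cite{habil}. Salter \cite{sa} studied systems of hyperelliptic curves on
Hirzebruch surfaces. Here $X$ is arbitrary, and the restriction falls on the
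line bundle, which has to be a square.
\\

So let $s_0,s_1$ be sections of a line bundle $L$ which span a Lefschetz
pencil. Its base locus $B$ is smooth, and the function $\pi=s_1/s_0$ has
non-degenerate critical points $p_1,\dots,p_N$ with distinct values
$x_1,\dots,x_N\in\CC$. We write $F_x$ for the member $s_1=xs_0$, $F_j$ for the
member through $p_j$, and $F=F_{x_0}$ for a general member. Throughout we
assume:
\begin{quote}
$V\subset H^0(X,2L)$ contains $s_0^2,s_0s_1,s_1^2$ and is $5$-jet ample.
\end{quote}
This holds for the complete system if $L$ is $3$-jet ample \cite{bs}, for
example if $L$ is at least the third power of a very ample bundle.

A distinguished system of paths from $x_0$ to the $x_j$ determines the
following data in $G(F)$. They are defined in section \ref{disc}.
\begin{itemize}
\item
The central element $\z$ is the loop $e^{i\vartheta}c$. The element $\z_B$ is
the image of the same loop under a natural map $G(B)\to G(F)$.
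\item
The automorphism $\tau_j$ is the monodromy around $x_j$.
\item
The subgroup $G_j$ consists of the loops which persist on $F_j$ with constant
value at $p_j$.
\item
The elements $\s_j,\s_j'$ are the meridians of the two branches of the
discriminant of $F_x$ which merge into the hyperplane $c(p_j)=0$ for
$x\to x_j$.
\end{itemize}

\begin{thm}
\label{main}
The group $G(X)$ is the quotient of the free product of $G(F)$ with the free
group on $u_1,\dots,u_N$ by the following relations:
\begin{enumerate}
\item
$u_jh=hu_j$ for all $h\in G_j$,
\item
$aba=bab$ for any two $a,b$ of the three elements
$\s_j,\ u_j,\ u_j^{-1}\s_j'u_j$,
\item
$(u_j\z)^{-2}\,\beta\,(u_j\z)^2=\tau_j(\beta)$ for all $\beta\in G(F)$,
\item
$u_i$ commutes with $\z u_j\z^{-1}$ for $j<i$,
\item
the element $Z=\z\,u_1\cdots u_N\,\z\,\z_B^{-1}$ is central.
\end{enumerate}
The fundamental group of the discriminant complement $\PP\U(X)$ is the further
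quotient by $Z=1$.
\end{thm}

It is enough to impose $i)$ and $iii)$ on generators, so only finitely many
relations are added to those of $G(F)$. For a complete system the hypotheses
pass from $X$ to $F$, and the theorem can be applied again until the dimension
is zero.
\\

On a surface everything can be expressed in topological terms. Let
$m=L\cdot L$. The pencil gives a closed oriented surface $F$, discs around the
$m$ base points, and vanishing cycles $c_1,\dots,c_N$ outside these discs. We
mark two points in each disc.

Take the complex line bundle of degree $2m$ on $F$, trivialised outside the
discs. Let $\BB$ be the fundamental group of the space of its $C^\infty$
sections with only positive non-degenerate zeros. The base point is a section
which is constant outside the discs and vanishes at the marked points. Then
$\BB$ is a central extension, by the loop $\z$, of the kernel in theorem
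\ref{curves}. Every arc $\alpha$ between two marked points defines a half twist
$\s_\alpha\in\BB$, and the Dehn twist along $c_j$ defines an automorphism
$\tau_j$.

\begin{thm}
\label{surfaces}
Let $X$ be a projective surface and $L$ a $3$-jet ample line bundle with
$H^1(X,L)=0$ and $L\cdot L-K_X\cdot L\geq7$. The fundamental group of the space
of smooth curves in $|2L|$ is generated by $\BB$ and $u_1,\dots,u_N$, subject
only to the relations
\begin{enumerate}
\item
$u_j\s_\alpha=\s_\alpha u_j$ if $\alpha$ is disjoint from $c_j$,
\item
$aba=bab$ for any two $a,b$ of $\s_j,\ u_j,\ u_j^{-1}\s_j'u_j$. Here
$\s_j,\s_j'$ are the half twists along an arc which crosses $c_j$ once and
along its image under $\tau_j$, ordered such that $\tau_j$ fixes $\s_j\s_j'$,
\item
$(u_j\z)^{-2}\,\beta\,(u_j\z)^2=\tau_j(\beta)$ for all $\beta\in\BB$,
\item
$u_i$ commutes with $\z u_j\z^{-1}$ for $j<i$,
\item
$\z\,u_1\cdots u_N\,\z$ is the product of the half twists inside the $m$ discs.
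\end{enumerate}
\end{thm}

Thus the group can be read off from the monodromy factorisation of the pencil.
There is no condition on the Kodaira dimension or on the fundamental group of
$X$.

Two limitations should be stated. We do not treat classes which are not
divisible by two, such as the system in \cite{wei}. And for $n\geq3$ the
answer is inductive: it takes as input the action of the monodromy on $G(F)$.
\\

The proof looks at divisors close to the union of two members of the pencil.
These unions form a plane, in which the double members form a conic and the
singular members give $N$ tangent lines. Relations $iv)$ and $v)$ come from
this configuration and $iii)$ comes from a neighbourhood of the conic.
Relations $i)$ and $ii)$ come from the points of tangency.

The idea of comparing $2L$ with $L$ in this way goes back to the degree
doubling of Lefschetz pencils, proposed by Donaldson and worked out by Smith
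\cite{sm} and by Auroux and Katzarkov \cite{ak}. They determine the monodromy
of the doubled pencil. We need a net instead of a pencil, in order to find all
relations among the meridians. The splitting of a tangency into three cusps in
section \ref{local} is familiar from the regeneration technique of Moishezon
\cite{mo}.

\section{the discriminants of the fibres}
\label{disc}

Paths are composed from left to right. We put $x_0$ to the right of all $x_j$.
The paths to the $x_j$ give counterclockwise loops $\gamma_j$, numbered such
that $\gamma_1\cdots\gamma_N$ is a simple loop around all $x_j$. Let $\DD$ be a
large disc containing these loops, and $\DD^\circ=\DD-\{x_1,\dots,x_N\}$. For a
singular member we define $\U(F_j)$ as the set of $c\in V$ with $c(p_j)\neq0$
which vanish transversally on $F_j-\{p_j\}$.

We use two general results. By Zariski's theorem \cite{hl}, the fundamental
group of a projective hypersurface complement is that of a general plane
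section, and it is generated by the loops in any transversal line. By Nori's
lemma \cite[1.5]{no}, a surjective algebraic submersion $M\to S$ of connected
manifolds with connected general fibre $M_s$ gives an exact sequence
$\pi_1M_s\to\pi_1M\to\pi_1S\to1$.

\begin{lemma}
\label{jets}
Let $Y\subset X$ be a closed submanifold. For $c$ outside a subset of
codimension three in $V$, the zero set of $c|_Y$ is smooth, or has one node,
two nodes, or one point of type $A_2$. These singularities are versally
unfolded by $V$. (If $\dim Y=0$, a node is simply a zero.)
\end{lemma}

\proof
By assumption $V$ maps onto $\bigoplus\OO_Y/{\mathfrak m}_{y_i}^{k_i}$ for
distinct points $y_i$ whenever $\sum k_i\leq6$. We have to exclude three
singular points, a degenerate singular point together with a second one, and a
point worse than $A_2$. These are conditions on jets with $(k_i)=(2,2,2)$,
$(3,2)$ and $(4)$, and each has codimension at least three when the points
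vary. Versality is a condition on the same jets.
\qed

We call a two-parameter family of hypersurfaces \emph{stable} if it has only
these singularities and unfolds them versally. Its discriminant is a curve with
nodes and cusps. If the local equations are perturbed slightly, this curve
moves by a small isotopy on any compact region with transversal boundary.

\begin{lemma}
\label{large}
Let $c$ range over a compact subset of $\U(B)$. If $R$ is large, then
$c-ts_0^2\in\U(F_x)$ for all $|t|\geq R$ and $x\in\DD$.
\end{lemma}

\proof
The zeros on $F_x$ are close to $B$, where $w=s_0$ is part of a coordinate
system. Eliminating $w$ from $c-tw^2$ by the Morse lemma with parameters leaves
the function $c|_B+O(1/t)$.
\qed

We fix a general $g\in\U(B)$ and use $c_*=g-Rs_0^2$ as base point in every
$\U(F_x)$. The map $c\mapsto c-Rs_0^2$ defines the homomorphism
$G(B)\to G(F)$, and hence $\z_B$. If $\delta\in G(F)$ denotes the loop
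$g-Re^{i\vartheta}s_0^2$, then
\begin{equation}
\label{zeta}
\z\ =\ \delta\,\z_B .
\end{equation}

\begin{lemma}
\label{line}
For fixed $x\in\DD$ and general $c\in V$, the group $\pi_1\U(F_x)$ is generated
by loops in the line $c+\CC s_0^2$.
\end{lemma}

\proof
Consider a divisorial component of the complement of $\U(F_x)$. Its tangent
hyperplane at a general point consists of the sections vanishing at some point
outside $B$, so it does not contain $s_0^2$. Hence the image of $\U(F_x)$ in
$V/\CC s_0^2$ has a complement of codimension at least two. It is therefore
simply connected, and Nori's lemma applies.
\qed

\begin{lemma}
\label{mono}
The fundamental group of
$\Y=\{\,(x,c)\mid x\in\DD^\circ,\ c\in\U(F_x)\,\}$
is a semidirect product of $G(F)$ with the free group on the loops
$\gamma_j\times\{c_*\}$.
\end{lemma}

\proof
After removing the fibres over a finite set $S$, the algebraic map
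$\Y\to\DD^\circ$ is a fibre bundle. It has the section $c_*$, so its
fundamental group is a semidirect product.

For $x\in S$ take a general line through $c_*$. By lemma \ref{jets} it is
transversal to the discriminant of $F_x$ and of all nearby members. The loops
in this line generate the group of a nearby member, so the meridian of $x$
acts trivially. Putting the removed fibres back kills exactly these meridians.
\qed

This defines $\tau_j(\beta)=\gamma_j^{-1}\beta\gamma_j$. Clearly
$\tau_j(\z)=\z$.

A compact subset of $\U(F_j)$ lies in $\U(F_x)$ for all $x$ near $x_j$.
Transport along the $j$-th path thus gives a map $\pi_1\U(F_j)\to G(F)$, whose
image is fixed by $\tau_j$. The space $\U(F_j)$ is the product of $\CC^*$ with
its slice $c(p_j)=c_*(p_j)$, and we let $G_j$ be the image of the fundamental
group of the slice. A loop along which $c(p_j)$ has winding number $k$ is
mapped into $\z^kG_j$. In particular the image of $G(B)$ lies in every $G_j$.

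Finally let $c$ be a general section vanishing at $p_j$. A small circle
$c-\theta s_0^2$, $|\theta|=\rho$, lies in $\U(F_j)$, and we join it to $c_*$
inside $\U(F_j)$. For $x$ near $x_j$ the function $c/s_0^2$ has two critical
points on $F_x$ close to $p_j$. Their values are approximately
$\pm\kappa\sqrt{x-x_j}$ with $\kappa\neq0$. So the disc $|\theta|\leq\rho$
meets the discriminant of $F_x$ twice. We let $\s_j,\s_j'$ be a geometric basis
of the twice punctured disc, such that $\s_j\s_j'$ is its boundary.

\paragraph{Definition}
Let $\Gamma$ be the group with the presentation of theorem \ref{main}, and put
$\bar\Gamma=\Gamma/\langle Z\rangle$.

\begin{lemma}
\label{choice}
In $\Gamma$ the relations $ii)$ hold for every choice of the pair $\s_j,\s_j'$.
\end{lemma}

\proof
The general sections vanishing at $p_j$ form a connected set, and $\tau_j$ acts
on the twice punctured disc by a half twist. So two choices differ by a power
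of $\tau_j$ and by conjugation with an element of $\z^kG_j$. Now $\z$ is central
in $G(F)$, the group $G_j$ commutes with $u_j$ by $i)$, and by $iii)$ the
automorphism $\tau_j$ is conjugation by $(u_j\z)^2$. Relation $iii)$ for
$\beta=\z$ says that $(u_j\z)^2$ commutes with $\z$, hence also with $u_j$. Thus
the two choices are conjugate under the centraliser of $u_j$.
\qed

\section{local models}
\label{local}

The union of the members $F_{x+\sqrt D}$ and $F_{x-\sqrt D}$ has the equation
$$
P_{x,D}\ =\ (s_1-xs_0)^2-Ds_0^2 .
$$
We study the singular points of the zero set of
$$
f\ =\ P_{x,D}+\e c ,
$$
where $x$, $D$ and $c\in V$ are bounded and $\e>0$ is small. We write
$\tilde c=c/s_0^2$ and $D_j=D-\e\tilde c(p_j)$. A \emph{suspension} of a
function is its sum with a non-degenerate quadratic form in further variables.

\begin{lemma}
\label{sing}
Let $R$ be large and $\e$ small.
\begin{itemize}
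\item[a)]
For $|D|\geq R\e$ all singular points are close to $B$ or to some $p_j$. Near
$B$, the function $f$ is a suspension of $\e\,(c|_B+O(\e/D))$.
\item[b)]
For $D=\e t$ with $|t|\leq R$ all singular points are close to $F_x$. There,
outside any fixed neighbourhood of the $p_j$, the function $f$ is a suspension
of $\e\,\big((c-ts_0^2)|_{F_x}+O(\e)\big)$.
\item[c)]
Suppose $|D-\e\tilde c|/\e$ is bounded away from zero on a fixed small
neighbourhood of $p_j$. Then there is a singular point in it precisely when
$x-x_j=\pm\sqrt{D_j}+O(\e)$, and this point is a node.
\end{itemize}
\end{lemma}

\proof
Near $B$ the sections $s=s_1-xs_0$ and $w=s_0$ are part of a coordinate system,
and $f=s^2-Dw^2+\e c$. If $|D|\geq R\e$, the equations $f_s=f_w=0$ have a unique
solution $s=O(\e)$, $w=O(\e/D)$. Inserting it gives the function in $a)$.

For $b)$ we use that $s$ is a coordinate near the smooth points of $F_x$. We
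solve $f_s=0$ by $s=O(\e)$ and insert the solution.

Away from $B$, and wherever $D-\e\tilde c\neq0$, the zero set consists of the
two sheets
$$
\pi\mp\sqrt{D-\e\tilde c}\ =\ x .
$$
In the situation of $a)$ or $c)$ the square root has derivatives of size
$O(\sqrt\e)$. So each of the two functions on the left has one critical point
near each $p_j$ and no others. It is non-degenerate, with value
$x_j\mp\sqrt{D_j}+O(\e)$. This proves $c)$ and the first claim of $a)$.
\qed

The remaining case is that of $x$ near $x_j$ and $D_j/\e$ near $0$. It is
modelled on the discriminant of the cubic $y^3-e_1y^2+e_2y-1$. This is the
curve $\cal T$ with three cusps which is parametrised by the double root $w$:
\begin{equation}
\label{deltoid}
e_1=2w+w^{-2},\qquad e_2=w^2+2w^{-1}.
\end{equation}
Its complement retracts to a large bidisc $|e_1|,|e_2|\leq A$, and we take the
corner $(A,A)$ as base point. The disc $e_2=A$ meets $\cal T$ near
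$e_1=\pm2\sqrt A$, and the disc $e_1=A$ meets it near $e_2=\pm2\sqrt A$.

\begin{lemma}
\label{artin}
There are a geometric basis $\s,\s'$ of the first disc and a meridian $u$ along
a straight path in the second disc, such that $\pi_1(\CC^2-{\cal T})$ is
presented by the generators $\s,\ u,\ u^{-1}\s'u$ and the braid relation between
any two of them.
\end{lemma}

\proof
The map (\ref{deltoid}) is injective. The projection of $\cal T$ to $e_2$ is
finite of degree three and ramified only at the cusps $w^3=1$. Let $a,b,c$ be
the meridians in the line $e_2=0$ along the segments from the origin, in
counterclockwise order and with $a$ on the negative axis. As $e_2$ runs from $0$
to $3$, the points of $b$ and $c$ meet in a cusp. By the symmetry of order three
and van Kampen's theorem, the group is presented by $a,b,c$ and the three braid
relations.

We go round this cusp and continue along the real axis to $e_2=A$. The three
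points are now near $-2\sqrt A$, $2\sqrt A$ and $A^2/4$. Let $\s,\s',u$ be their
meridians along paths in the upper half plane. Then $\s=a$, and the pair
$(\s',u)$ is obtained from $(b,c)$ by Hurwitz moves. Because $bcb=cbc$, it is
one of
$$
(b,c),\qquad (c,\,c^{-1}bc),\qquad (bcb^{-1},\,b).
$$
The elements $\s,\s'$ exchange the two large roots along opposite half circles.
So they act on the logarithms of the roots as reflections in distinct parallel
walls, and they cannot satisfy the braid relation. This leaves the third pair,
and $(a,b,c)=(\s,u,u^{-1}\s'u)$.

Finally we slide $u$ along the real branch $e_2^2\approx4e_1$ into the disc
$e_1=A$.
\qed

Now let $c$ depend holomorphically on $(x,D)$, with a general value $c^0$ at
$(x_j,0)$. We consider the family $f=P_{x,\e t}+\e c$ over the bidisc
$$
K_j\ =\ \{\,(x,t)\mid |x-x_j|\leq r,\ |t|\leq R\,\}
$$
and denote its discriminant by $\Delta$. We call $|x-x_j|=r$ the \emph{side}
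and $|t|=R$ the \emph{end} of $K_j$.

The line $c^0-ts_0^2$ leaves $\U(F_j)$ at $t_0=\tilde c^0(p_j)$, and at finitely
many other points $t_1,\dots,t_l$ where a single node appears on
$F_j-\{p_j\}$. We take $R$ larger than all $|t_i|$. Let $\Phi$ be the
fundamental group of the $t$-disc minus $t_0,\dots,t_l$, and $\delta\in\Phi$ the
boundary loop. Let $\Phi_0$ be the subgroup of loops with winding number zero
around $t_0$. We regard $\Phi$ as a group of loops in the side.

By lemma \ref{sing} $c)$, the end minus $\Delta$ is a space of close pairs of
points in a disc punctured at $x_j$. Its fundamental group is generated by the
half twist $\delta$ and a loop $u$ which takes one point round $x_j$.

\begin{prop}
\label{bidisc}
If first $r$ and then $\e$ is small enough, $\pi_1(K_j-\Delta)$ is generated by
$\Phi$, $u$ and a pair $\s,\s'$ in the side as in section \ref{disc}. The
product $\s\s'$ is a meridian of $t_0$ in $\Phi$, and the only other relations
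are
$$
[u,\Phi_0]=1,\qquad (u\delta)^2=(\delta u)^2,
$$
and the three braid relations between $\s,\ u,\ u^{-1}\s'u$.
\end{prop}

\proof
Put $\xi=x-x_j$ and $\theta=t-\tilde c(p_j)$. We fix a small $\rho$, take
$r\ll\rho^2$, and cut $K_j$ along $|\theta|=\rho$.

On the part $|\theta|\geq\rho$ we apply lemma \ref{sing} $b)$ and $c)$. The curve
$\Delta$ consists of discs close to $t=t_i$, $1\leq i\leq l$, and of a curve
close to $\xi^2=\e\theta$. So the complement fibres over a punctured annulus,
with a section in the side. The fibre is a twice punctured disc, and a loop
acts on it by the half twist raised to its winding number around $t_0$. The
fundamental group of this part is therefore
$$
\langle\,\Phi,u\mid [u,\Phi_0]=1,\ (u\delta)^2=(\delta u)^2\,\rangle .
$$

On the part $|\theta|\leq\rho$ singular points can only occur near $p_j$. With
the Morse function $q=\pi-x_j$ we have
$$
f/s_0^2\ =\ (q-\xi)^2+\e\,(\tilde c-\tilde c(p_j)-\theta).
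$$
Since $c^0$ is general, $d\tilde c(p_j)$ is not isotropic for the Hessian of
$q$. Hence the polar curve $dq\wedge d\tilde c=0$ is smooth at $p_j$, and it has
a coordinate $v$ with
$$
q=v^2,\qquad \tilde c-\tilde c(p_j)=\kappa v+O(v^2),\qquad\kappa\neq0 .
$$
All critical points of $f/s_0^2$ lie on this curve. They are exactly the
critical points of the restriction, because along the curve the differential is
a multiple of $d\tilde c$. So $\Delta$ is parametrised by the singular point
$v$:
$$
\xi=v^2+\frac{\e\kappa}{4v}\,(1+O(v)),\qquad
\theta=\kappa v\,(1+O(v))+\frac{\e\kappa^2}{16v^2}\,(1+O(v)).
$$
With $\mu^3=\e\kappa/8$ we substitute $v=\mu w$, $\xi=\mu^2e_2$ and
$\theta=\kappa\mu e_1/2$. This gives (\ref{deltoid}), up to the factors
$1+O(v)$.

On a large bidisc in $(e_1,e_2)$ the curve therefore converges to $\cal T$, and
the cusps persist by stability. Outside this bidisc there are two disjoint
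smooth ends. For large $w$ we have $\theta^2\approx\kappa^2\xi$, and this end
leaves through $|\xi|=r$. For small $w$ we have $\xi^2\approx\e\theta$, and this
end leaves through $|\theta|=\rho$. So the part $|\theta|\leq\rho$ is
homeomorphic to the model of lemma \ref{artin}, with matching boundary faces.

The common face has its group generated by $\s\s'$ and the meridian of lemma
\ref{artin}. This meridian is $\delta^ku\delta^{-k}$ for some $k$, and we achieve
$k=0$ by changing the connecting path. Van Kampen's theorem gives the claim.
\qed

\section{generators and relations}
\label{rel}

Let $\Br$ be the braid group of two points in $\CC-\{x_1,\dots,x_N\}$, based at
$x_0\pm\sqrt{D_0}$ with $D_0>0$ small. Let $\delta$ be the counterclockwise half
twist of the two points, and let $u_j$ move the left point along $\gamma_j$.
According to \cite{la},
\begin{equation}
\label{braid}
\Br=\big\langle\,\delta,u_1,\dots,u_N\ \big|\ (u_j\delta)^2=(\delta u_j)^2,\ \
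[u_i,\delta u_j\delta^{-1}]=1\text{ for }j<i\,\big\rangle .
\end{equation}
The braid $(u_j\delta)^2$ is the full twist of $x_j$ and both points. So the
translation of the pair along $\gamma_j$ is $(u_j\delta)^2\delta^{-2}$. The braid
which takes the right point round everything else is
$\delta u_1\cdots u_N\delta$.

\begin{prop}
\label{sound}
There is a homomorphism $\phi:\Gamma\to G(X)$ which sends $Z$ to the loop
$e^{i\vartheta}f$.
\end{prop}

\proof
By lemma \ref{sing}, the maps
$$
(x,c)\mapsto P_{x,0}+\e c\qquad\text{and}\qquad(x,D,c)\mapsto P_{x,D}+\e c
$$
send compact families into $\U(X)$ once $\e$ is small. In the first map
$(x,c)\in\Y$. In the second, $x\pm\sqrt D$ are distinct regular values of $\pi$
and $c\in\U(B)$. We get homomorphisms
\begin{equation}
\label{two}
\pi_1\Y\longrightarrow G(X),\qquad \Br\times G(B)\longrightarrow G(X).
\end{equation}
The base points are joined by $P_{x_0,D}+\e g$ with $R\e\leq D\leq D_0$. By
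lemma \ref{sing} $a)$ and $c)$, the same increase of $|D|$ can be applied to
families. So the two homomorphisms agree on $G(B)$ and on $\delta$, and
$\gamma_j\in\pi_1\Y$ has the same image as $(u_j\delta)^2\delta^{-2}$.

This defines $\phi$ on $G(F)$ and on the $u_j$. In $G(X)$ the element $\z_B$
commutes with $\delta$ and with all $u_j$. By (\ref{zeta}), relation $iv)$ follows
from (\ref{braid}). Also $\gamma_j=(u_j\z)^2\z^{-2}$, which gives $iii)$.

Relations $i)$ and $ii)$ hold in $K_j-\Delta$ by proposition \ref{bidisc}, since
$\Phi_0$ maps onto $G_j$ by lemma \ref{line}. By the argument of lemma
\ref{choice} the choice of $\s_j,\s_j'$ does not matter.

For $v)$ consider the sections $(s_1-as_0)(\nu s_1-s_0)+\e g$ with $a$ fixed and
$\nu$ in a small disc around $0$. They lie in $\U(X)$, so the boundary circle is
contractible. On this circle they are equal to
$$
\nu\,\big((s_1-as_0)(s_1-\nu^{-1}s_0)+\e\nu^{-1}g\big).
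$$
Hence the loop $e^{i\vartheta}f$ is equal to
$\delta u_1\cdots u_N\delta\,\z_B=Z$. This loop is central.
\qed

\section{Zariski arguments}

Let $E\subset V$ be the span of $s_0^2,s_0s_1,s_1^2$, and let $\lambda:E\to V$ be
a general linear map. The sections
$$
P+\e\lambda(P),\qquad P\in E,
$$
form a plane in $\PP V$. It is general for $\e=1$, so Zariski's theorem applies
to it for all but finitely many $\e$. We identify this plane with $\PP E$ and
write $\Delta$ for its discriminant curve. Thus for small $\e>0$
\begin{equation}
\label{plane}
\pi_1(\PP E-\Delta)\ \stackrel{\cong}{\longrightarrow}\ \pi_1\PP\U(X).
\end{equation}

In $\PP E$ we have the conic $Q$ of squares, the tangent lines $\ell_j$ of pairs
containing $F_j$, and the curve $C_B$ of all $P$ with $\lambda(P)\notin\U(B)$.
The value of $\lambda$ at any given point can be varied freely. By lemma
\ref{jets} and transversality we may therefore assume:
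\begin{itemize}
\item
the family $\lambda(P)|_B$ is stable, and $C_B$ meets $Q\cup\bigcup\ell_j$
transversally at smooth points,
\item
the family $(\lambda(P_{x,0})-ts_0^2)|_{F_x}$ with parameters $(x,t)$ is stable
for $x\neq x_j$,
\item
the values of $\lambda$ at the points $x_0,x_1,\dots,x_N,\infty$ of $Q$ are
general.
\end{itemize}
We take $g=\lambda(P_{x_0,0})$. Then we choose $\DD$ large, $R$ large, $r$ small
and $\e$ small, in this order, and such that all boundaries below are
transversal to the curves in question.

The region $|D|\leq R\e$ over $\DD$ extends, by means of the other chart of the
pencil, to a tubular neighbourhood of $Q$. We cut $\PP E$ into
\begin{itemize}
\item
the exterior $O$ of this tube,
\item
the bidiscs $K_j$ over the discs $|x-x_j|\leq r$,
\item
the part $T$ of the tube over the rest of $\DD$,
\item
the part $K_\infty$ of the tube over the complement of $\DD$.
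\end{itemize}

\begin{lemma}
\label{outer}
There is a homomorphism $\psi_O:\pi_1(O-\Delta)\to\bar\Gamma$, induced by
$P\mapsto(P,\lambda(P))$.
\end{lemma}

\proof
We apply lemma \ref{sing} $a)$ and $c)$ in affine charts of the pencil. They show
that in $O$ the curve $\Delta$ is carried to $C_B\cup\bigcup\ell_j$ by a small
isotopy. So up to homotopy $O-\Delta$ maps to the space
$$
\{\,(P,c)\in E\times\U(B)\mid P\text{ defines two distinct smooth members}\,\}
\big/\,\CC^* .
$$
If we remove the irreducible divisor where one member is $F_\infty$, the
fundamental group is $\Br\times G(B)$. As in the proof of proposition
\ref{sound}, the meridian of that divisor is inverse to
$\delta u_1\cdots u_N\delta\,\z_B$.

We map $G(B)$ to $\bar\Gamma$ through $G(F)$, send $u_j$ to $u_j$, and send
$\delta$ to $\z\z_B^{-1}$. The image of $G(B)$ commutes with $\z\z_B^{-1}$, and
with $u_j$ by $i)$. The relations (\ref{braid}) then follow from $iii)$ with
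$\beta=\z$ and from $iv)$. The meridian is sent to $Z^{-1}=1$.
\qed

\begin{lemma}
\labelsep=0pt\label{tube}
There is a homomorphism $\psi_T:\pi_1(T-\Delta)\to\bar\Gamma$, induced by
$(x,t)\mapsto(x,\lambda(P_{x,0})-ts_0^2)$. Its image contains that of $G(F)$,
and it agrees with $\psi_O$ on $O\cap T-\Delta$.
\end{lemma}

\proof
By lemma \ref{sing} $b)$ and stability, a small isotopy of $T$ carries $\Delta$
to the discriminant of the given family. So $T-\Delta$ maps to $\Y$. By lemma
\ref{mono} and relation $iii)$ we can map $\pi_1\Y$ to $\bar\Gamma$ with
$\gamma_j\mapsto(u_j\z)^2\z^{-2}$. The loops over $x_0$ generate $G(F)$ by lemma
\ref{line}.

On $O\cap T-\Delta$ both maps factor up to homotopy through
$\DD^\circ\times\{|t|=R\}\times\U(B)$. Its fundamental group is generated by the
$\gamma_j$, $\delta$ and $G(B)$. The two homomorphisms agree on $G(B)$ by
definition and on $\delta$ by (\ref{zeta}). They agree on $\gamma_j$ because
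$(u_j\delta)^2\delta^{-2}=(u_j\z)^2\z^{-2}$ in $\bar\Gamma$.
\qed

\begin{prop}
\label{complete}
There is a surjective homomorphism $\psi:\pi_1(\PP E-\Delta)\to\bar\Gamma$
whose composition with the map $\bar\phi:\bar\Gamma\to\pi_1\PP\U(X)$ induced by
$\phi$ is the isomorphism (\ref{plane}).
\end{prop}

\proof
By van Kampen's theorem, $\psi_O$ and $\psi_T$ define a homomorphism on
$\pi_1(O\cup T-\Delta)$. We add the remaining pieces, each along its connected
boundary.

On $\pi_1(K_j-\Delta)$ we use the presentation of proposition \ref{bidisc}. We
send $u$ to $u_j$, and we send $\Phi,\s,\s'$ to their classes in $G(F)$. The
subgroup $\Phi_0$ goes to $G_j$ and $\delta$ goes to $\z\z_B^{-1}$. So the
relations are respected by $i)$, $iii)$ and lemma \ref{choice}.

The group of the end is generated by $u$ and $\delta$, so there this map agrees
with $\psi_O$. The group of the side is generated by $\Phi,\s,\s'$ and
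$\gamma_j$. On $\Phi,\s,\s'$ the map agrees with $\psi_T$ by definition. The loop
$\gamma_j$ also lies in the end, and $\psi_O(\gamma_j)=\psi_T(\gamma_j)$. Thus
the homomorphism extends over $K_j$.

In $K_\infty$ the curve $\Delta$ is a union of disjoint discs which are
transversal to the fibres and miss the outer face, because $\infty$ is a general
point and $\DD$ is large. So the inclusion of the boundary into
$K_\infty-\Delta$ is an isomorphism on $\pi_1$, and adding this piece does not
change the group.

The resulting map $\psi$ is onto, as its image contains the $u_j$ and the image
of $G(F)$. On $O$ and on $T$ the inclusion into $\PP\U(X)$ is homotopic to the
composition of the maps of lemmas \ref{outer} and \ref{tube} with those defining
(\ref{two}). The loops in $O$ and $T$ generate $\pi_1(\PP E-\Delta)$, since the
generators for $K_j$ lie in its boundary. Hence $\bar\phi\circ\psi$ is the map
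(\ref{plane}).
\qed

\section{Conclusion}

\proof[ of theorem \ref{main}]
By proposition \ref{complete}, $\psi$ is surjective and $\bar\phi\circ\psi$ is
bijective. So $\bar\phi$ is an isomorphism, which is the claim for $\PP\U(X)$.

The group $G(X)$ is a central extension of $\pi_1\PP\U(X)$ by the loop
$\phi(Z)$. This loop has infinite order, since its linking number with the
discriminant is the degree of the latter. So $\phi$ is bijective on the central
subgroups and on the quotients, and it is an isomorphism.
\qed

\proof[ of theorem \ref{surfaces}]
We take $V=H^0(X,2L)$ and identify the data of theorem \ref{main}. As
$H^1(X,L)=0$, the space $V$ restricts to the complete system on each member of
the pencil. Its degree is $2m\geq2g+5$ by adjunction, where $g$ now denotes the
genus of $F$.

The system $|L|$ contains a curve with a single cusp, so two of its vanishing
cycles meet exactly once. All vanishing cycles are conjugate under monodromy.
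Hence the $c_j$ are non-separating, the $F_j$ are irreducible, and $g\geq1$.

The space of $C^\infty$ sections which defines $\BB$ fibres over the
configuration space of $2m$ points. The fibre has the homotopy type of
$C^\infty(F,\CC^*)\simeq S^1\times H^1(F,\ZZ)$. So $\BB$ is an extension of the
kernel of $\Br_{2m}(F)\to H_1(F,\ZZ)$ by $\langle\z\rangle\cong\ZZ$. By theorem
\ref{curves} the same is true of $G(F)$, and the inclusion gives
$G(F)\cong\BB$.

We trivialise $2L$ outside the discs by $s_0^2$. The base section $c_*$ has two
zeros near each base point and is nearly constant elsewhere. Along the loop
$\z_B$ each of these pairs performs a half twist. The monodromy of the pencil
can be chosen trivial on the discs, so $\tau_j$ is induced by the Dehn twist
along $c_j$. This identifies $iii)$, $iv)$ and $v)$.

The group $G_j$ comes from a hypersurface complement in an affine space. It is
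therefore generated by meridians, which are half twists along arcs in
$F-c_j\cong F_j-\{p_j\}$. We claim that it contains all such half twists.

Consider the Abel--Jacobi map from the configuration space of $2m$ points on
$F_j-\{p_j\}$ to the generalised Jacobian of $F_j$, which has fundamental group
$H_1(F-c_j,\ZZ)$. By Nori's lemma, the group of the general fibre maps onto the
kernel $\cal K$ of
$$
\Br_{2m}(F-c_j)\longrightarrow H_1(F-c_j,\ZZ).
$$
The same holds for every fibre. Indeed each fibre is open in a linear system
of degree at least $2g+5$. A general line in that system is transversal to the
complement of the fibre, and it deforms to such lines in the neighbouring
systems. So every braid in $\cal K$ comes from $G_j$.

The surface $F-c_j$ is connected, so any two arcs in it are related by a braid.
We can correct this braid to lie in $\cal K$ by moving a third point along a loop
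which avoids the arc. Hence the half twists along all arcs in $F-c_j$ are
conjugate under $G_j$. This proves the claim and identifies $i)$.

Finally, a general section vanishing at $p_j$ has a simple zero there on each
branch of $F_j$. On $F$ we get one zero on each side of $c_j$. The elements
$\s_j,\s_j'$ are the half twists along two arcs between these zeros, which cross
$c_j$ once and differ by $\tau_j$. By the argument just given, $\cal K$ acts
transitively on the arcs which cross $c_j$ once. So any of them can be used in
$ii)$.
\qed

\subsection{special cases and checks}

\paragraph{The degree of the discriminant}
Write $d_Y$ for the degree of the discriminant of $Y$. Taking linking numbers in
relation $v)$ gives
$$
d_X\ =\ N+2d_F-d_B .
$$
On a surface with Euler number $e$ we have $N=e+2K_X\cdot L+3m$,
$d_F=K_X\cdot L+5m$ and $d_B=m$. The result $e+4K_X\cdot L+12m$ agrees with the
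classical formula for the class of $2L$.

\paragraph{Four points on the line}
The case $X=\PP^1$, $L=\OO(2)$ is below our bound, but it allows a check of the
conventions by hand. In the standard generators of the spherical braid group,
$G(F)$ is generated by $\s_1,\s_3$, and we have $\z=\s_1\s_3$, $\z_B=1$ and
$u_1=\s_2$. For $j=1$, relation $ii)$ amounts to the usual braid relations, and
$iii)$ says that $(\s_2\s_1\s_3)^2$ exchanges $\s_1$ and $\s_3$. Together with
Zariski's relation $\s_1\s_2\s_3^2\s_2\s_1=1$, the equation $Z=1$ gives
$u_2=\s_3^2\s_2\s_3^{-2}$. Then $iv)$ is the commutation of the half twists along
two nested arcs.

\paragraph{Plane sextics}
For $X=\PP^2$ and $L=\OO(3)$, theorem \ref{surfaces} applies to a pencil of
cubics. The group of the space of smooth sextics is obtained from the group
$\BB$ of $18$ points on a torus by adding one generator for each of the twelve
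nodal cubics.

\end{document}
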